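# Mean-field criticality for percolation on lamplighter groups and other groups with disconnected half-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that critical Bernoulli bond percolation satisfies the triangle condition on every Cayley graph of every finitely generated group that maps onto $\mathbb Z$ with a kernel that is not finitely generated. The critical exponents $\beta$, $\gamma$ and $\delta$ therefore take their mean-field values on these graphs. In fact, we show that the critical two-point function belongs to $\ell^r$ for every $r>1$.

The class includes the lamplighter groups, the solvable Baumslag–Solitar groups and the non-abelian free solvable groups, with arbitrary finite generating sets. These groups are amenable, and only power-law bounds with non-sharp exponents were previously known for them. The proof has no small parameter. It adapts the tilted susceptibility, introduced by Hutchcroft for nonunimodular graphs, to a setting in which the modular function is trivial.

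## 1 Introduction

Let $G$ be an infinite, connected, locally finite, transitive graph with a root $o$. **Bernoulli bond percolation** with parameter $p$ declares each edge of $G$ to be **open** with probability $p$, independently of the other edges. We write $\mathbf P_p$ and $\mathbf E_p$ for probabilities and expectations. The **cluster** $K$ of the root is the set of vertices joined to $o$ by open paths, and the **critical parameter** $p_c$ is the infimum of those $p$ for which $K$ is infinite with positive probability. The **two-point function** is $\tau_p(x,y)=\mathbf P_p(x\leftrightarrow y)$, and $G$ satisfies the **triangle condition** if
$$
\nabla_{p_c}=\sum_{x,y}\tau_{p_c}(o,x)\,\tau_{p_c}(x,y)\,\tau_{p_c}(y,o)<\infty .
$$
This condition, due to Aizenman and Newman [2], forces the phase transition on $G$ to have the same exponents as that on a tree. A folklore conjecture, recorded by Kozma [20], predicts it whenever the corresponding sum for the random walk Green function converges. The following is a special case.

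**Conjecture 1.1.** *Every transitive graph of exponential growth satisfies the triangle condition.*

The conjecture is now known for nonamenable graphs. Schonmann [25] proved it under a quantitative nonamenability assumption, Kozma [20] for a product of two trees, and Hutchcroft [15] for graphs with a nonunimodular quasi-transitive group of automorphisms. A recent preprint of OpenAI [23] shows that $\tau_{p_c}$ is a bounded operator on $\ell^2$ for every nonamenable quasi-transitive graph, and this implies the triangle condition.

On an amenable graph that operator is always unbounded, since its norm equals $\mathbf E_{p_c}|K|=\infty$. To our knowledge, every previous proof of the triangle condition on an amenable, locally finite, transitive graph is perturbative. The principal examples are the lace expansion results of Hara and Slade [12] and of Fitzner and van der Hofstad [8] for $\mathbb Z^d$.

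Much less is known for amenable graphs of exponential growth, of which the basic example is the lamplighter group $\mathbb Z_2\wr\mathbb Z$. Peres, Pete and Scolnicov [24] ruled out infinite critical clusters in a half-space of one of its Cayley graphs. Hutchcroft ruled them out on all transitive graphs of exponential growth [13], and then obtained power-law bounds [16, 17]. The exponents in these bounds are far from the predicted values.

In this paper we prove Conjecture 1.1 for a class of groups that contains many of the standard amenable examples. All Cayley graphs are taken with respect to finite generating sets.

**Theorem 1.2.** *Let $\Gamma$ be a finitely generated group with a surjective homomorphism $h:\Gamma\to\mathbb Z$ whose kernel is not finitely generated. Then every Cayley graph of $\Gamma$ satisfies the triangle condition.*

**Corollary 1.3.** *The triangle condition holds on every Cayley graph of each of the following groups.*

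1. *A wreath product $L\wr\mathbb Z^d$, where $d\ge1$ and $L$ is non-trivial and finitely generated.*
2. *A Baumslag–Solitar group $BS(1,n)$ with $n\geq2$.*
3. *A free solvable group of finite rank at least two and derived length at least two.*
4. *A finitely generated group having one of these groups as a quotient.*

Further examples appear in Section 7. We do not prove Conjecture 1.1 in full. In particular, Theorem 1.2 does not apply to polycyclic groups.

### 1.1 Critical exponents

On a unimodular transitive graph, and hence on a Cayley graph, the triangle condition implies the three estimates below. This is due to Aizenman and Newman [2] and Barsky and Aizenman [3], together with Kozma [21]. A proof in the stated generality is given in [18]. The symbol $\asymp$ means that the ratio of the two sides is bounded above and below by positive constants.

**Theorem 1.4** (Mean-field exponents). *On every Cayley graph of a group as in Theorem 1.2,*
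$$
\begin{aligned}
\mathbf E_p|K|&\asymp (p_c-p)^{-1} &&\text{as } p\uparrow p_c,\\
\mathbf P_{p_c}(|K|\ge n)&\asymp n^{-1/2} &&\text{as } n\to\infty,\\
\mathbf P_p(|K|=\infty)&\asymp p-p_c &&\text{as } p\downarrow p_c.
\end{aligned}
$$

### 1.2 Sparseness of critical clusters

We deduce Theorem 1.2 from a stronger statement, which says that the critical cluster has small intersection with every set chosen in advance.

**Theorem 1.5.** *Let $G$ be a Cayley graph of a group $\Gamma$ as in Theorem 1.2. For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that*
$$
\mathbf E_{p_c}|K\cap\Lambda|\le C_\varepsilon|\Lambda|^{\varepsilon}
$$
*for every finite $\Lambda\subseteq\Gamma$. Consequently $\tau_{p_c}(o,\cdot)\in\ell^r(\Gamma)$ for every $r>1$.*

The range of $r$ is optimal, because $\tau_{p_c}(o,\cdot)$ is never summable. The triangle condition needs only $r=3/2$.

### 1.3 Tilting without a modular function

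The method of [15] uses the logarithm of the modular function as a height. Vertices are weighted exponentially in their height to form a *tilted susceptibility*. Fekete's lemma supplies an exact exponential rate for crossing slabs, and this rate is compared with the exponential expansion of the layers.

We use the homomorphism $h$ as the height. Tilting in the whole graph now gains nothing: the sum $\sum_x\tau_p(o,x)e^{\lambda h(x)}$ is even and convex in $\lambda$, so it is infinite at $p_c$ for every $\lambda$. The layers do not expand either.

What replaces expansion is an observation of Bieri, Neumann and Strebel [5]. After possibly changing the sign of $h$, the half-space $\{h\geq0\}$ is disconnected. The components of the half-spaces $\{h\ge n\}$ then form a branching tree, on which $\Gamma$ acts fixing an end. We tilt the susceptibility of a *half-space*, taking $\lambda$ equal to the critical Fekete rate. Climbing $n$ levels then has subexponential cost, but gives access to exponentially many disjoint copies of the half-space. This shows that a critical half-space cluster has finite expected intersection with the boundary. The rest of the proof carries that estimate into the bulk.

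Several other ideas are borrowed. Our second moment estimates rest on Gladkov's three-point inequality [9], which was applied to hyperscaling questions in [19]. The gain from attaching many half-spaces along a common boundary is the theme of the work of Duminil-Copin, Garban and Tassion on book graphs [6]. We also use the bridge decomposition of Hammersley and Welsh [11]. Bridges and tilting were combined for self-avoiding walk in [14].

### 1.4 Organisation of the paper

- Section 2 describes the geometry of half-spaces and lists the results that we quote.
- Section 3 uses the tilted susceptibility to prove the boundary estimate.
- Section 4 bounds the weights of bridges, and shows that the critical susceptibility of a slab is subexponential in its width.
- Section 5 shows that critical percolation restricted to a finite set $\Lambda$ has susceptibility $|\Lambda|^{o(1)}$.
- Section 6 deduces Theorems 1.2 and 1.5.
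- Section 7 contains examples and open problems.

**About constants.** The proof uses several limits with no control of their rates, and gives no explicit bound on $\nabla_{p_c}$.

## 2 Background and basic tools

For the rest of the paper we fix $\Gamma$ and $h$ as in Theorem 1.2, together with a finite symmetric generating set. The edges of $G$ join $x$ to $xs$ for generators $s$, so that $\Gamma$ acts by left multiplication. The root $o$ is the identity. Constants may depend on $G$ and $h$, and are uniform over $p\in[p_c/2,p_c]$.

### 2.1 Half-spaces and branches

We call $h(x)$ the **height** of $x$, and define the **slabs** and **half-spaces**
$$
S_{a,b}=\{x:a\le h(x)\le b\},\qquad H_n=S_{n,\infty}.
$$
Sets of vertices are identified with the subgraphs they induce. The next lemma is part of the theory in [5], and we include its short proof.

**Lemma 2.1.** *At least one of $H_0$ and $S_{-\infty,0}$ is disconnected.*

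*Proof.* Suppose that both are connected, and let $t$ be a generator of positive height. Consider a path between two elements of $\ker h$ with minimum height $-n<0$. Let $v_1,\dots,v_k$ be a maximal run of vertices at this height, preceded by $v_0$ and followed by $v_{k+1}$.

Replace the run by $v_1t,\dots,v_kt$, and join consecutive terms of $v_0,v_1t,\dots,v_kt,v_{k+1}$ inside the connected set $H_{1-n}$. Up to translation only finitely many pairs occur, so the joining paths can be taken of bounded length. Hence there is a constant $C$ such that all the new vertices have negative height when $n>C$.

Repeating this operation moves the path into $H_{-C}$. The symmetric operation then moves it into $S_{-C,C}$, after increasing $C$ if necessary. This slab lies within bounded distance of $\ker h$. Thus $\ker h$ is generated by elements of bounded length, a contradiction. ∎

Replacing $h$ by $-h$ if necessary, **we assume that $H_0$ is disconnected**. We fix a generator $t$ with $h(t)>0$.

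For $i\geq 0$, take a word of height $-i$ and sort its letters in decreasing order of height. This gives the following observation.

> (2.1) Every vertex of height $i\ge0$ is joined to $\ker h$ by a path in $H_0$ whose sequence of steps depends only on $i$.

The **branch** $U(x)$ is the component of $x$ in $H_{h(x)}$, and its **level** is $h(x)$. We have $U(xy)=xU(y)$. Two branches are either disjoint or nested. More precisely,
$$
h(x)\le h(y)\ \text{ and }\ U(x)\cap U(y)\ne\emptyset\quad\Longrightarrow\quad U(y)\subseteq U(x).\tag{2.2}
$$

**Lemma 2.2.** *There are $m\ge1$ and words $w_0,w_1$ of height $m$ such that $U(w_0)$ and $U(w_1)$ are disjoint subsets of $U(o)$. The word $w_0$ is a power of $t$, and the path from $o$ traced by either word lies in $S_{0,m-1}$ except for its last vertex.*

*Proof.* By (2.1) there is $x\in\ker h\setminus U(o)$. Fix a word for $x$, and put $w_0=t^{2M}$ and $w_1=t^Mxt^M$. For large $M$ the paths have the required property with $m=2Mh(t)$. Finally, $U(w_0)\subseteq t^MU(o)$ and $U(w_1)\subseteq t^MU(x)$, and these two sets are disjoint. ∎

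By induction, the $2^k$ products of $k$ factors from $\{w_0,w_1\}$ have pairwise disjoint branches. In particular $G$ has exponential growth, and so $p_c<1$ by [22].

### 2.2 Percolation inequalities

We write $x\overset{\Lambda}{\longleftrightarrow}y$ if there is an open path from $x$ to $y$ inside $\Lambda$. The probabilities of such events are increasing and left-continuous in $p$. Besides the Harris and BK inequalities [10, Chapter 2], we use the following results.

**Sharpness** [1, 2, 7]. The susceptibility $\chi_p=\mathbf E_p|K|$ is finite for $p<p_c$ and infinite at $p_c$.

**Tree-graph inequality** [2]. If every vertex of a graph has expected cluster size at most $\chi$, then the cluster $C$ of any vertex satisfies
$$
\mathbf E|C|^k\le (2k-3)!!\,\chi^{2k-1}\qquad(k\ge2).\tag{2.3}
$$

**Change of parameter** [10, Theorem 2.38]. If $E$ is a connection event and $\gamma\geq1$, then
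$$
\mathbf P_{p^\gamma}(E)\le\mathbf P_p(E)^\gamma.\tag{2.4}
$$

**Gladkov's inequality** [9]. For Bernoulli bond percolation on any locally finite graph and any vertices $x,y,z$,
$$
\mathbf P(x\leftrightarrow y\leftrightarrow z)^2\le 8\,\mathbf P(x\leftrightarrow y)\,\mathbf P(y\leftrightarrow z)\,\mathbf P(z\leftrightarrow x).\tag{2.5}
$$

**Power-law bounds** [16, Theorem 1.2], [17, Theorem 1.1]. On a unimodular transitive graph of exponential growth there are constants $c,C>0$ such that
$$
\mathbf P_{p_c}(|K|\ge n)\le Cn^{-c}\quad(n\geq1),\qquad \chi_p\le C(p_c-p)^{-C}\quad(p<p_c).\tag{2.6}
$$

We also record two elementary facts. If $Z_w\ge0$ are random variables and $c_w\ge0$ are weights, then Cauchy–Schwarz gives
$$
\sum_w c_w\mathbf P(Z_w>0)\ge\frac{\left(\sum_w c_w\mathbf EZ_w\right)^2}{\sum_w c_w\mathbf EZ_w^2}.\tag{2.7}
$$
If $Q\geq0$ is a symmetric matrix and $f\ge0$, then the arithmetic-geometric mean inequality gives
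$$
\sum_{i,j}\sqrt{f(i)f(j)}\,Q(i,j)\le\|f\|_1\,\sup_i\sum_jQ(i,j).\tag{2.8}
$$

### 2.3 Two a priori estimates

Define the half-space two-point functions
$$
\tau_p^+(x,y)=\mathbf P_p\big(x\overset{H_{h(x)}}{\longleftrightarrow}y\big),\qquad
\tau_p^-(x,y)=\mathbf P_p\big(x\overset{S_{-\infty,h(x)}}{\longleftrightarrow}y\big),
$$
and let $K^+$ be the cluster of $o$ in $H_0$. The first lemma is our counterpart of the bound $\alpha_{p_c}\ge1$ in [15].

**Lemma 2.3.** *If $\mathcal W$ is a collection of pairwise disjoint branches contained in $H_0$, then*
$$
\sum_{W\in\mathcal W}\mathbf P_{p_c}(K^+\cap W\neq\emptyset)\le1 .
$$

*Proof.* Let $p<p_c$ and $W\in\mathcal W$, and reveal all edges that are not inside $W$. The cluster $K^+$ meets $W$ exactly when some $z\in W$ is joined to $o$ in $H_0$ by revealed open edges. Choose such a $z$. Its cluster in $U(z)\subseteq W$ depends only on unrevealed edges, and has conditional mean size $\mathbf E_p|K^+|$. Hence
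$$
\mathbf E_p|K^+\cap W|\ge\mathbf P_p(K^+\cap W\ne\emptyset)\,\mathbf E_p|K^+| .
$$
Sum over $W$, divide by $\mathbf E_p|K^+|<\infty$, and let $p\uparrow p_c$. ∎

For a set $\Lambda\subseteq H_0$ containing $o$, we define the **restricted susceptibility**
$$
\Phi(\Lambda)=\sum_y\mathbf P_{p_c}\big(o\overset{\Lambda}{\longleftrightarrow}y\big).
$$
The second lemma reduces arbitrary starting points to this case.

**Lemma 2.4.** *For every $\Lambda\subseteq\Gamma$ and $x\in\Lambda$,*
$$
\sum_y\mathbf P_{p_c}\big(x\overset{\Lambda}{\longleftrightarrow}y\big)\le\Phi(\Lambda^{-1}\Lambda\cap H_0)^2 .
$$

*Proof.* Cut a simple open path from $x$ to $y$ in $\Lambda$ at a lowest vertex $v$. This gives edge-disjoint open paths from $v$ to $x$ and from $v$ to $y$, both inside $v(\Lambda^{-1}\Lambda\cap H_0)$. Apply the BK inequality and sum over $v$ and $y$, noting that $(v,y)\mapsto(v^{-1}x,v^{-1}y)$ is injective. ∎

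## 3 The tilted susceptibility of a half-space

The **surface susceptibility** is
$$
A_p=\mathbf E_p|K^+\cap\ker h|=\sum_{y\in\ker h}\tau_p^+(o,y).
$$
This section proves the following estimate.

**Proposition 3.1.** $A_{p_c}<\infty$.

We first choose the tilt. Let $\pi_p(n)=\mathbf P_p(K^+\cap H_n\ne\emptyset)$.

**Lemma 3.2.** *There is $\alpha\in[0,\infty)$ such that $\pi_{p_c}(n)=e^{-\alpha n+o(n)}$, and such that the **tilted half-space susceptibility***
$$
X_p=\sum_w\tau_p^+(o,w)\,e^{\alpha h(w)}
$$
*is finite for every $p<p_c$.*

*Proof.* Reveal the edges that are not inside $H_n$. If $K^+$ meets $H_n$, choose $z\in H_n$ joined to $o$ in $H_0$ by revealed open edges. Conditionally, $z$ is joined to $H_{h(z)+n'}$ inside $H_{h(z)}$ with probability $\pi_p(n')$. Therefore $\pi_p(n+n')\ge\pi_p(n)\pi_p(n')$. Since $\pi_p(n)\geq p^n$, Fekete's lemma gives a finite $\alpha\ge0$ with
$$
\pi_{p_c}(n)=e^{-\alpha n+o(n)}\qquad\text{and}\qquad\pi_{p_c}(n)\le e^{-\alpha n}.
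$$

If $\alpha=0$ then $X_p\le\chi_p<\infty$. Otherwise write $p=p_c^\gamma$ with $\gamma>1$. Choose $1<r<\gamma$, and let $r'$ be the conjugate exponent. Hölder's inequality and (2.4) give
$$
\sum_{h(w)=n}\tau_p^+(o,w)\le\big(\mathbf E_p|K|^{r'}\big)^{1/r'}\pi_p(n)^{1/r}\le\big(\mathbf E_p|K|^{r'}\big)^{1/r'}e^{-\alpha\gamma n/r}.
$$
The moment is finite by (2.3), and $\gamma/r>1$, so $X_p<\infty$. ∎

*Proof of Proposition 3.1.* Suppose that $A_{p_c}=\infty$, so that $A_p\to\infty$ as $p\uparrow p_c$. Fix $k\ge1$, and put $N=2^k$ and $n=km$. Choose a finite set $B\subseteq H_0$ such that
$$
\mathbf P_p\big(o\overset{B}{\longleftrightarrow}H_n\big)\ge\tfrac12\pi_{p_c}(n)
$$
for all $p$ close to $p_c$. In this proof, asymptotic notation refers to $p\uparrow p_c$ with $k$ and $B$ fixed.

Reveal the edges of $B$ that are not inside $H_n$. On the displayed event, choose $z\in B\cap H_n$ joined to $o$ by revealed open edges. We work conditionally on the revealed edges. The plan is to pass from the boundary points of the cluster of $z$ in $U(z)$ to other branches of the same level.

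Consider pairs $i=(y_i,u_i)$, where $y_i\in U(z)$ has height $h(z)$, and $u_i\ne w_0^k$ is a product of $k$ factors from $\{w_0,w_1\}$. The **link** of $i$ is the walk that descends from $y_i$ to $y_iw_0^{-k}$ by steps $t^{-1}$, and then follows $u_i$ to
$$
v_i=y_iw_0^{-k}u_i .
$$
Lemma 2.2 gives the following properties.

- The link lies in $H_0$, has no edge inside $H_{h(z)}$, and ends at height $h(z)$.
- For fixed $y_i$, the $N-1$ branches $U(v_i)$ are disjoint from each other and from $U(z)$.

Let $I$ be the set of pairs whose links avoid $B$. Only $O(1)$ pairs are excluded. Let $L_i$ be the event that the link of $i$ is open, and define
$$
Z_w=\sum_{i\in I}\mathbf 1\big(z\overset{U(z)}{\longleftrightarrow}y_i\big)\,\frac{\mathbf 1(L_i)}{\mathbf P_p(L_i)}\,\mathbf 1\big(v_i\overset{U(v_i)}{\longleftrightarrow}w\big),\qquad c_w=e^{\alpha(h(w)-h(z))}.
$$
If $Z_w>0$ then $w\in K^+$. The three kinds of factor depend on three disjoint sets of unrevealed edges: those inside $U(z)$, those not inside $H_{h(z)}$, and those inside $H_{h(z)}\setminus U(z)$. In particular,
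$$
\sum_wc_w\mathbf EZ_w=\big((N-1)A_p-O(1)\big)X_p.\tag{3.1}
$$

Now expand $\sum_wc_w\mathbf EZ_w^2$ as a sum over $i,j\in I$. For each $i$, only $O(1)$ links share an edge with the link of $i$. The total contribution of these pairs is $O(A_pX_p)$.

For the remaining pairs the link events are independent. By (2.5) and Cauchy–Schwarz,
$$
\sum_wc_w\mathbf P_p\big(v_i\leftrightarrow v_j\leftrightarrow w\text{ in }H_{h(z)}\big)\le\sqrt{8\,\tau_p^+(v_i,v_j)}\;X_p .
$$
Applying (2.5) also to $z,y_i,y_j$, we find that these pairs contribute at most
$$
8X_p\sum_{i,j}\sqrt{\tau_p^+(z,y_i)\,\tau_p^+(z,y_j)}\;Q(i,j),\qquad Q(i,j)=\sqrt{\tau_p^+(y_i,y_j)\,\tau_p^+(v_i,v_j)} .
$$

Fix $i$. The entry $Q(i,j)$ vanishes unless $v_j\in U(v_i)$. Among such $j$, each value of $y_j$ occurs at most once, and each value of $v_j$ occurs at most $N$ times. Cauchy–Schwarz therefore gives $\sum_jQ(i,j)\le\sqrt N A_p$. By (2.8),
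$$
\sum_wc_w\mathbf EZ_w^2\le\big(8N^{3/2}A_p^2+O(A_p)\big)X_p.\tag{3.2}
$$

Insert (3.1) and (3.2) into (2.7), and average over the revealed edges. Since $A_p\to\infty$ and $h(z)\ge n$, we obtain
$$
X_p\ge\tfrac12\pi_{p_c}(n)\,e^{\alpha n}\left(\frac{(N-1)^2}{8N^{3/2}}-o(1)\right)X_p .
$$
By Lemma 3.2 we may cancel $X_p$. Letting $p\uparrow p_c$ gives
$$
2^{k/2}\,\pi_{p_c}(km)\,e^{\alpha km}\le64 .
$$
This is false for large $k$, because $\pi_{p_c}(km)e^{\alpha km}$ decays at most subexponentially in $k$. ∎

## 4 Bridges and slabs

A **bridge** is a path whose heights all lie between the heights of its endpoints. For $y\in H_0$, let
$$
g_p(y)=\mathbf P_p\big(o\overset{S_{0,h(y)}}{\longleftrightarrow}y\big).
$$
Note that $g_p(y)>0$ only if $y\in U(o)$. For a set $\mathcal A\subseteq H_0$ we put $g_p(\mathcal A)=\sum_{y\in\mathcal A}g_p(y)$. For a branch $U\subseteq H_0$ we put
$$
g_p[U]=\sum_{y:\,U(y)=U}g_p(y).
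$$

A set $\mathcal A\subseteq H_0$ is an **antichain** if any two of its elements with different heights have disjoint branches. For example, the set of all vertices of a given non-negative height is an antichain. Define
$$
a_p(n)=\sup\{g_p(\mathcal A):\mathcal A\subseteq H_n\text{ is an antichain}\},\qquad
\sigma_p=\sum_{y\in\ker h}\sqrt{\tau_p^-(o,y)\,\tau_p^+(t,yt)} .
$$
The term $y=o$ shows that $\sigma_p\geq1$, and Cauchy–Schwarz shows that $\sigma_p\le\chi_p$. **We omit the subscript $p$ when $p=p_c$.**

The goals of this section are the following two propositions.

**Proposition 4.1.** *The quantities $\sigma$, $a(0)$ and $\sum_Ug[U]^2$ are finite, where the sum is over all branches contained in $H_0$.*

**Proposition 4.2.** *We have $\Phi(S_{0,D})=e^{o(D)}$ as $D\to\infty$.*

### 4.1 Gluing at an antichain

The quantity $\sigma_p$ controls the overcounting that occurs when a bridge is followed by a connection in the half-space above it. Given a finite antichain $\mathcal A$, define $\kappa_{\mathcal A}(yt)=p\,g_p(y)$ for $y\in\mathcal A$, and let $\kappa_{\mathcal A}$ vanish outside $\mathcal At$. Convolution is defined by $(\kappa*f)(w)=\sum_x\kappa(x)f(x^{-1}w)$. For $0\le D\le\infty$, write
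$$
\tau_p^D(w)=\mathbf P_p\big(o\overset{S_{0,D}}{\longleftrightarrow}w\big).
$$

**Lemma 4.3** (Gluing). *Suppose that $\sigma_p<\infty$. Let $\mathcal A$ be a finite antichain with $\mathcal At\subseteq S_{0,L}$, and let $f$ be a summable function with $0\le f\le\tau_p^D$. Then*
$$
\big\|\min\{\kappa_{\mathcal A}*f,\ \tau_p^{D+L}\}\big\|_1\ge\frac{p\,g_p(\mathcal A)}{9\sigma_p}\,\|f\|_1 .
$$

*Proof.* Put $\theta=f/\tau_p^D\in[0,1]$, with $0/0=0$. For $y\in\mathcal A$, let $B_y$ be the event that $o$ is joined to $y$ in $S_{0,h(y)}$ and the edge from $y$ to $yt$ is open. Let $C_y$ be the cluster of $yt$ in the slab $yt\,S_{0,D}$. Define
$$
Z_w=\sum_{y\in\mathcal A}\mathbf 1(B_y)\,\mathbf 1(w\in C_y)\,\theta\big((yt)^{-1}w\big).
$$
Since $B_y$ and $C_y$ are independent, $\mathbf EZ_w=(\kappa_{\mathcal A}*f)(w)$. Moreover, $\mathbf P(Z_w>0)\le\tau_p^{D+L}(w)$.

If $y$ and $y'$ can both contribute to $Z_w$, then $w\in U(y)\cap U(y')$, and so $h(y)=h(y')$. For such a pair, $B_y\cap B_{y'}$ is independent of $(C_y,C_{y'})$. Applying (2.5) in the lower slab gives
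$$
\mathbf P_p(B_y\cap B_{y'})\le p\sqrt{8\,g_p(y)\,g_p(y')\,\tau_p^-(y,y')} .
$$
Applying it in the upper slab, and then using $\theta\le\sqrt\theta$ and Cauchy–Schwarz, gives
$$
\sum_w\theta\big((yt)^{-1}w\big)\,\theta\big((y't)^{-1}w\big)\,\mathbf P_p(w\in C_y\cap C_{y'})\le\sqrt{8\,\tau_p^+(yt,y't)}\;\|f\|_1 .
$$
By (2.8) and translation invariance,
$$
\sum_w\mathbf EZ_w^2\le8\sigma_p\,p\,g_p(\mathcal A)\|f\|_1=8\sigma_p\sum_w\mathbf EZ_w .
$$
Finally, $\mathbf P(Z_w>0)\ge(\mathbf EZ_w)^2/\mathbf EZ_w^2$. Summing over those $w$ with $\mathbf EZ_w>0$ and using Cauchy–Schwarz once more, we get
$$
\sum_w\min\{\mathbf EZ_w,\mathbf P(Z_w>0)\}\ge\sum_w\frac{(\mathbf EZ_w)^2}{\mathbf EZ_w+\mathbf EZ_w^2}\ge\frac{\sum_w\mathbf EZ_w}{1+8\sigma_p}.
$$
The claim follows since $\sigma_p\ge1$. ∎

### 4.2 From antichains to arbitrary sets

The next lemma is a version of the heavy–light decomposition of a tree.

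**Lemma 4.4.** *There is a constant $C$ such that, for every $p\in[p_c/2,p_c]$, every $n\geq0$, and every collection $\mathcal U$ of $k\geq1$ branches contained in $H_n$,*
$$
\sum_{U\in\mathcal U}g_p[U]\le C\,a_p(n)\,(1+\log k).
$$

*Proof.* For a branch $W$, let $\nu(W)$ be the number of members of $\mathcal U$ contained in $W$. Let $Y=\{y:U(y)\in\mathcal U\}$, so that $1\le\nu(U(y))\le k$ for $y\in Y$.

The branches $U(yw_0)$ and $U(yw_1)$ are disjoint subsets of $U(y)$. We can therefore choose $y^*\in\{yw_0,yw_1\}$ with
$$
\nu(U(y^*))\le\tfrac12\nu(U(y)).
$$
The map $y\mapsto y^*$ is at most two-to-one. By the Harris inequality, $g_p(y^*)\ge c\,g_p(y)$ for a constant $c>0$.

Partition $Y$ according to the value of $j=\lfloor\log_2\nu(U(y))\rfloor$ and the residue of $h(y)$ modulo $m$. There are at most $m(1+\log_2k)$ classes, so it suffices to show that the image of each class is an antichain.

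Let $x$ and $y$ belong to the same class, with $h(x)<h(y)$. Then $h(x^*)\le h(y)$. If $U(x^*)$ met $U(y^*)$, it would meet $U(y)$, and so would contain $U(y)$ by (2.2). This is impossible because $\nu(U(x^*))<2^j\le\nu(U(y))$. ∎

*Proof of Proposition 4.1.* Let $p\in[p_c/2,p_c)$, so that $\sigma_p<\infty$. Apply Lemma 4.3 with $D=\infty$ and $f=\tau_p^+(o,\cdot)$. Its left side is at most $\|f\|_1$, and hence
$$
a_p(0)\le9\sigma_p/p.\tag{4.1}
$$
By Lemma 4.4, the $k$th largest of the numbers $g_p[U]$ is at most $Ca_p(0)(1+\log k)/k$. Therefore
$$
\sum_Ug_p[U]^2\le C'\sigma_p^2.\tag{4.2}
$$

Now let $y\in U(o)\cap\ker h$. Cut a simple open path from $o$ to $y$ in $S_{-\infty,0}$ at a lowest vertex $u^{-1}$. The BK inequality gives
$$
\tau_p^-(o,y)\le\sum_{u\in H_0}g_p(u)\,g_p(uy).
$$
Since $U(uy)=uU(y)=U(u)$, summing over $y$ yields
$$
\sum_{y\in U(o)\cap\ker h}\tau_p^-(o,y)\le\sum_Ug_p[U]^2\le C'\sigma_p^2.\tag{4.3}
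$$

Only vertices $y\in U(o)$ contribute to $\sigma_p$, since $\tau_p^+(t,yt)=0$ otherwise. Also $\sum_{y\in\ker h}\tau^+(t,yt)=A_{p_c}$, which is finite by Proposition 3.1. Choose a finite set $F\subseteq\ker h$ such that the terms of this sum outside $F$ add up to at most $1/(4C')$. Cauchy–Schwarz and (4.3) give
$$
\sigma_p\le|F|+\tfrac12\sigma_p .
$$
Thus $\sigma_p\le2|F|$ for all $p\in[p_c/2,p_c)$. The proposition follows on letting $p\uparrow p_c$ here and in (4.1) and (4.2). ∎

### 4.3 The susceptibility of a slab

We use the following decomposition of a simple path in $H_0$ that starts at $v_0=o$. Let $v_1$ be its last vertex of maximal height. Let $v_2$ be the last vertex of minimal height on the part after $v_1$, and continue alternately until the path ends.

The pieces between successive $v_i$ are edge-disjoint bridges. Their **spans** $n_i=|h(v_i)-h(v_{i-1})|$ satisfy
$$
n_1\ge n_2>n_3>\cdots.\tag{4.4}
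$$

*Proof of Proposition 4.2.* Write $\Xi(D)=\Phi(S_{0,D})$. For $0\le i<R$, let $q(R,i)$ be the expected number of vertices of height $i$ that can be reached from $o$ by a simple open path consisting of a bridge up to height $R$ followed by a bridge down.

The vertices of a given height form an antichain, so the BK inequality gives
$$
q(R,i)\le a(0)^2.
$$
We may also extend the path to $\ker h$ using (2.1). The extension multiplies the endpoint on the right by a fixed element, so it is injective on endpoints. The Harris inequality gives
$$
q(R,i)\le C_i\,\mathbf E_{p_c}\big[|K^+\cap\ker h|\,\mathbf 1(K^+\cap H_R\ne\emptyset)\big].
$$
The cluster $K^+$ is almost surely finite by (2.6). Proposition 3.1 and dominated convergence now show that $q(R,i)\to0$ as $R\to\infty$ for each fixed $i$.

Consider a simple open path from $o$ in $S_{0,D}$, and let $R=h(v_1)$. Either the path is a single bridge, or its part after $v_2$ lies in $S_{i,R-1}$, where $i=h(v_2)$. By the BK inequality,
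$$
\Xi(D)\le(D+1)\,a(0)+\sum_{R=1}^D\sum_{i=0}^{R-1}q(R,i)\,\Xi(R-1-i).
$$
In particular $\Xi(D)$ is finite for every $D$, by induction.

Fix $\delta>0$, and put
$$
M_D=\max_{j\le D}e^{-\delta j}\Xi(j),\qquad \varepsilon_R=\sum_{i<R}q(R,i)e^{-\delta i}.
$$
Our two bounds on $q$ imply that $\varepsilon_R\to0$. The recursion gives
$$
e^{-\delta D}\Xi(D)\le(D+1)\,a(0)\,e^{-\delta D}+M_{D-1}\sum_{R=1}^D\varepsilon_Re^{-\delta(D-R)} .
$$
For large $D$ the right side is at most $1+M_{D-1}/2$. Hence $M_D$ is bounded. Since $\delta$ was arbitrary, the proof is complete. ∎

Let $K_D$ be the cluster of $o$ in $S_{0,D}$. By Lemma 2.4, every vertex of this slab has expected cluster size at most $\Phi(S_{0,D})^2$ within it. Proposition 4.2 and (2.3) therefore give
$$
\mathbf E_{p_c}|K_D|^k=e^{o(D)}\qquad\text{for each fixed }k\geq1.\tag{4.5}
$$

## 5 Critical percolation inside a finite set

We now extend the slab estimate to arbitrary finite sets. Throughout this section $p=p_c$.

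**Proposition 5.1.** *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that $\Phi(\Lambda)\le C_\varepsilon|\Lambda|^\varepsilon$ for every finite $\Lambda\subseteq H_0$ containing $o$.*

**Proof overview.** The sequence $a(n)$ is decreasing, and we distinguish two cases according to its limit $a_*$.

If $a_*=0$, then the bridges available inside $\Lambda$ have total weight $o(\log|\Lambda|)$, and the bridge decomposition suffices.

If $a_*>0$, then there are antichains of weight bounded below that give very little weight to any single branch. Gluing copies of such an antichain produces a connection of small cost whose final branch is very hard to predict. Attaching these connections to the cluster in $\Lambda$ leads to many disjoint branches, whose number is limited by Lemma 2.3.

### 5.1 The case of light antichains

*Proof of Proposition 5.1 when $a_*=0$.* Let $\Lambda'=\Lambda^{-1}\Lambda\cap H_0$, and let $b(j)$ be the sum of $g(y)$ over the elements $y\in\Lambda'$ of height $j$.

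Decompose a simple open path from $o$ in $\Lambda$ into bridges as in Section 4.3. The increment of each bridge, read from bottom to top, belongs to $\Lambda'$. The sequence of increments determines the vertices $v_i$. By (4.4), the spans are non-increasing and no value occurs more than twice. The BK inequality gives
$$
\Phi(\Lambda)\le\prod_{j\ge0}(1+b(j))^2\le\exp\big(2g(\Lambda')\big).
$$

For any $n\geq 0$, the elements of $\Lambda'$ of height less than $n$ contribute at most $n\,a(0)$ to $g(\Lambda')$. The others determine at most $|\Lambda|^2$ branches. By Lemma 4.4,
$$
g(\Lambda')\le n\,a(0)+C\,a(n)\,(1+2\log|\Lambda|).
$$
It remains to choose $n$ with $4Ca(n)\le\varepsilon$. ∎

### 5.2 The case of heavy antichains

**Lemma 5.2.** *Suppose that $a_*>0$, and let $0<\varepsilon<1/10$. There is a constant $C$ such that, for all large $N$, there are integers $1\le j\le D\le C\log N$ with the following property. For every collection $\mathcal B$ of at most $2N^3$ branches of level $j$,*
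$$
\mathbf P\big(K_D\text{ meets a branch of level }j\text{ that is not in }\mathcal B\big)\ge N^{-13\varepsilon}.
$$

*Proof.* Put
$$
c=\min\Big\{\frac12,\ \frac{p_c\,a_*}{18\sigma}\Big\},\qquad\eta=c^{1/\varepsilon}.
$$
By Proposition 4.1 there is $n$ such that $g[U]\le\eta$ for every branch $U\subseteq H_n$. Choose a finite antichain $\mathcal A\subseteq H_n\cap U(o)$ with $g(\mathcal A)\ge a_*/2$. Write $\kappa=\kappa_{\mathcal A}$, and let $L$ be the maximal height in $\mathcal At$.

Define $f_0=\mathbf 1_{\{o\}}$ and $f_{k}=\min\{\kappa*f_{k-1},\,\tau^{kL}\}$ for $k\geq1$. Lemma 4.3 and induction give
$$
\|f_k\|_1\ge c^k,\qquad f_k\le\tau^{kL},\qquad f_k\le\kappa^{*k}.\tag{5.1}
$$

We claim that, for every vertex $v$,
$$
\sum_{w:\,v\in U(w)}\kappa^{*k}(w)\le\eta^k.\tag{5.2}
$$
For $k=1$, all $y\in\mathcal A$ with $v\in U(yt)$ have the same branch, since $\mathcal A$ is an antichain. Their total weight is therefore at most $\eta$. For larger $k$, write $w=xw'$ with $x\in\mathcal At$ and $w'$ a product of $k-1$ elements of $\mathcal At$. Since $\mathcal At\subseteq U(o)$, we have $U(w')\subseteq U(o)$. Thus $v\in U(w)$ implies both $v\in U(x)$ and $x^{-1}v\in U(w')$, and (5.2) follows by induction.

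Let $k$ be minimal with $\eta^k\le N^{-5}$, and put $D=kL$. Then $D=O(\log N)$ and $c^k\ge cN^{-5\varepsilon}$. The function $f_k$ is supported in $S_{1,D}$. By (5.1), there is $j\in[1,D]$ such that the vertices of height $j$ carry $f_k$-mass at least $cN^{-5\varepsilon}/D$.

Let $T$ be the set of vertices of height $j$ whose branches are not in $\mathcal B$. By (5.2), the other vertices of height $j$ carry mass at most $2N^{-2}$. Hence, for large $N$,
$$
\mathbf E|K_D\cap T|\ge\sum_{w\in T}f_k(w)\ge N^{-6\varepsilon}.
$$
By (4.5) we have $\mathbf E|K_D|^2=N^{o(1)}$. Cauchy–Schwarz now gives $\mathbf P(K_D\cap T\ne\emptyset)\ge N^{-13\varepsilon}$ for large $N$. ∎

*Proof of Proposition 5.1 when $a_*>0$.* Let $0<\varepsilon<1/10$. It suffices to show that $\Phi(\Lambda)\le N^{15\varepsilon}$ whenever $N=|\Lambda|$ is large. Take $j$ and $D$ from Lemma 5.2.

For $z\in\Lambda$, let $C_z$ be the cluster of $z$ in the slab $zS_{0,D}$. Let $\mathcal W_z$ be the collection of branches $W\subseteq U(z)$ of level $h(z)+j$ such that
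$$
W\cap\Lambda=\emptyset\qquad\text{and}\qquad\mathbf P\big(z\overset{H_{h(z)}}{\longleftrightarrow}W\big)\le N^{-3}.
$$
The first condition excludes at most $N$ branches. By Lemma 2.3, the second excludes at most $N^3$.

Call $z$ **successful** if $o\overset{\Lambda}{\longleftrightarrow}z$ and $C_z$ meets a member of $\mathcal W_z$. Both events are increasing, so Lemma 5.2 and the Harris inequality give
$$
\mathbf P(z\text{ is successful})\ge N^{-13\varepsilon}\,\mathbf P\big(o\overset{\Lambda}{\longleftrightarrow}z\big).\tag{5.3}
$$

Fix a residue class modulo $D$, and let $\Lambda_0$ consist of the elements of $\Lambda$ with heights in this class. We claim that the distinct members of
$$
\mathcal W=\bigcup_{z\in\Lambda_0}\mathcal W_z
$$
are disjoint. This is clear for branches of equal level. Otherwise, suppose that $W\in\mathcal W_z$ meets $W'\in\mathcal W_{z'}$, where $h(z')\ge h(z)+D$. Then $W$ meets $U(z')$ and has level at most $h(z')$. By (2.2) it contains $z'$, which contradicts $W\cap\Lambda=\emptyset$.

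Call $z\in\Lambda_0$ **exceptional** if either of the following holds:

- $|C_z|>N^\varepsilon$;
- there is $z'\in\Lambda_0$ of the same height, with $C_{z'}\ne C_z$, such that both clusters meet the same member of $\mathcal W_z\cap\mathcal W_{z'}$.

For large $N$, the first event has probability at most $1/N$. This follows from Markov's inequality and (4.5), using a moment of order greater than $2/\varepsilon$. For a given $z'$, the BK inequality and Lemma 2.3 bound the probability of the second event by
$$
\sum_{W\in\mathcal W_z\cap\mathcal W_{z'}}\mathbf P\big(z\overset{H_{h(z)}}{\longleftrightarrow}W\big)\,\mathbf P\big(z'\overset{H_{h(z)}}{\longleftrightarrow}W\big)\le N^{-3}.
$$
The expected number of exceptional vertices is therefore at most $2$.

To each successful, non-exceptional $z\in\Lambda_0$, assign a branch in $\mathcal W_z$ that meets $C_z$. This branch also meets $K^+$. Vertices that are assigned the same branch have the same height and the same cluster $C_z$, so there are at most $N^\varepsilon$ of them. By Lemma 2.3,
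$$
\sum_{z\in\Lambda_0}\mathbf P(z\text{ is successful})\le2+N^\varepsilon\sum_{W\in\mathcal W}\mathbf P(K^+\cap W\ne\emptyset)\le2+N^\varepsilon .
$$
Summing over the $D$ residue classes and applying (5.3), we conclude that
$$
\Phi(\Lambda)\le D\,N^{13\varepsilon}(2+N^\varepsilon)\le N^{15\varepsilon}
$$
for all large $N$. ∎

## 6 The triangle condition

It remains to remove the restriction that paths stay inside a prescribed set. The point is that a connection whose probability is only polynomially small is essentially confined to a deterministic set of polynomial size.

*Proof of Theorem 1.5.* Let $\Lambda\subseteq\Gamma$ have size $N\ge2$, let $\varepsilon>0$, and let $p<p_c$. The set
$$
\Omega=\Big\{z:\tau_p(o,z)\ge\frac1{N\chi_p}\Big\}
$$
contains $o$ and has at most $N\chi_p^2$ elements. A simple open path from $o$ to $y$ either stays in $\Omega$ or visits some $z\notin\Omega$. By the BK inequality,
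$$
\tau_p(o,y)\le\mathbf P_{p_c}\big(o\overset{\Omega}{\longleftrightarrow}y\big)+\sum_{z\notin\Omega}\tau_p(o,z)\,\tau_p(z,y)\le\mathbf P_{p_c}\big(o\overset{\Omega}{\longleftrightarrow}y\big)+\frac1N .
$$
Sum over $y\in\Lambda$, and apply Lemma 2.4 and Proposition 5.1. This gives
$$
\mathbf E_p|K\cap\Lambda|\le1+C_\varepsilon^2\,(N\chi_p^2)^{4\varepsilon}.\tag{6.1}
$$

Let $c$ be as in (2.6), and take $n=\lceil N^{1/c}\rceil$ and $p=(1-1/n)p_c$. Percolation at $p$ is obtained from critical percolation by deleting each open edge independently with probability $1/n$. A path with at most $n-1$ edges survives with probability at least $1/e$. Therefore
$$
\mathbf E_{p_c}|K\cap\Lambda|\le N\,\mathbf P_{p_c}(|K|>n)+e\,\mathbf E_p|K\cap\Lambda| .
$$

By (2.6), the first term is bounded and $\chi_p$ is at most a fixed power of $N$. Hence (6.1) gives
$$
\mathbf E_{p_c}|K\cap\Lambda|\le C'_\varepsilon N^{C\varepsilon},
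$$
where $C$ does not depend on $\varepsilon$. This proves the first assertion.

It follows that, for every $\varepsilon>0$, the $N$th largest value of $\tau_{p_c}(o,\cdot)$ is $O(N^{\varepsilon-1})$. This proves the second assertion. ∎

*Proof of Theorems 1.2 and 1.4.* Write $\tau=\tau_{p_c}(o,\cdot)$. Young's convolution inequality and Theorem 1.5 give
$$
\nabla_{p_c}=(\tau*\tau*\tau)(o)\le\|\tau\|_{3/2}^3<\infty .
$$
Theorem 1.4 now follows from the implication recalled in Section 1.1. ∎

**Remark 6.1.** The same argument gives $\tau^{*k}(o)\le\|\tau\|_{k/(k-1)}^k$ for every $k\ge2$. Thus every polygon diagram is finite at $p_c$.

## 7 Examples and open problems

### 7.1 Groups covered by the theorem

*Proof of Corollary 1.3.* For $L\wr\mathbb Z^d$, let $h$ be the first coordinate of the position of the lamplighter. A finitely generated subgroup of $\ker h$ changes lamps in only finitely many hyperplanes, so it is a proper subgroup of $\ker h$.

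For $BS(1,n)=\mathbb Z[1/n]\rtimes\mathbb Z$, the kernel of the projection to $\mathbb Z$ is $\mathbb Z[1/n]$, which is not finitely generated.

The hypothesis of Theorem 1.2 passes from a quotient to the whole group, because one kernel maps onto the other. This proves item 4. It also proves item 3, since those groups map onto $\mathbb Z\wr\mathbb Z$. ∎

The first argument applies equally to $L\wr Q$ for every finitely generated group $Q$ that maps onto $\mathbb Z$. The second applies to every strictly ascending HNN extension of a finitely generated group, where the kernel is a strictly increasing union of subgroups. Theorem 1.2 thus covers many finitely presented amenable groups.

It also covers every finitely generated metabelian group that is not polycyclic. For such a group the complement of the Bieri–Neumann–Strebel invariant is non-empty [5]. It is a rationally defined polyhedron by the theorem of Bieri and Groves [4], and so contains the class of a homomorphism onto $\mathbb Z$. The kernel of that homomorphism is not finitely generated [5].

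### 7.2 Further questions

Our argument needs exactly disjoint copies of a half-space. These are not available in polycyclic groups, whose subgroups are all finitely generated. The following seems to be the simplest remaining case of Conjecture 1.1.

**Question 7.1.** *Does the triangle condition hold on $\mathbb Z^2\rtimes_M\mathbb Z$ when $M\in SL_2(\mathbb Z)$ is hyperbolic?*

The proof does not decide which case of Section 5 occurs, and Proposition 4.2 is presumably far from sharp. Comparison with branching random walk suggests a positive answer to the next question.

**Question 7.2.** *Under the hypotheses of Theorem 1.2, is $\Phi(S_{0,D})\asymp D$, and is $\sum_{h(y)=n}g(y)\asymp 1/n$?*

## Glossary of notation

| Symbol | Meaning | Section |
|---|---|---|
| $S_{a,b}$, $H_n$ | Slabs and upper half-spaces | 2.1 |
| $U(x)$ | The component of $x$ in $H_{h(x)}$ | 2.1 |
| $t$ | A fixed generator of positive height | 2.1 |
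| $w_0,w_1$ | Words of height $m$ with disjoint branches | 2.1 |
| $\tau_p^\pm$, $K^+$ | Half-space two-point functions, and the cluster of $o$ in $H_0$ | 2.3 |
| $\Phi(\Lambda)$ | Critical susceptibility of $o$ inside $\Lambda$ | 2.3 |
| $A_p$, $X_p$ | Surface susceptibility and tilted half-space susceptibility | 3 |
| $g_p$, $a_p(n)$ | Bridge weight and maximal antichain weight | 4 |
| $\sigma_p$ | The overcounting constant in the gluing lemma | 4 |
| $\tau_p^D$, $K_D$ | Two-point function and cluster of $o$ in $S_{0,D}$ | 4.1, 4.3 |

## References

1. M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. *Comm. Math. Phys.* 108 (1987).
2. M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. *J. Stat. Phys.* 36 (1984).
3. D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. *Ann. Probab.* 19 (1991).
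4. R. Bieri and J. R. J. Groves. The geometry of the set of characters induced by valuations. *J. Reine Angew. Math.* 347 (1984).
5. R. Bieri, W. D. Neumann and R. Strebel. A geometric invariant of discrete groups. *Invent. Math.* 90 (1987).
6. H. Duminil-Copin, C. Garban and V. Tassion. Long-range order for critical Book-Ising and Book-percolation. *Comm. Math. Phys.* (2023).
7. H. Duminil-Copin and V. Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. *Comm. Math. Phys.* 343 (2016).
8. R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. *Electron. J. Probab.* 22 (2017).
9. N. Gladkov. Percolation inequalities and decision trees. arXiv:2408.08457.
10. G. Grimmett. *Percolation*, second edition. Springer, 1999.
11. J. M. Hammersley and D. J. A. Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. *Quart. J. Math.* 13 (1962).
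12. T. Hara and G. Slade. Mean-field critical behaviour for percolation in high dimensions. *Comm. Math. Phys.* 128 (1990).
13. T. Hutchcroft. Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters. *C. R. Math. Acad. Sci. Paris* 354 (2016).
14. T. Hutchcroft. Self-avoiding walk on nonunimodular transitive graphs. *Ann. Probab.* 47 (2019).
15. T. Hutchcroft. Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs. *J. Amer. Math. Soc.* 33 (2020). arXiv:1711.02590.
16. T. Hutchcroft. Locality of the critical probability for transitive graphs of exponential growth. *Ann. Probab.* 48 (2020).
17. T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. *Probab. Math. Phys.* 1 (2020).
18. T. Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. *J. Stat. Phys.* 189 (2022).
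19. T. Hutchcroft. Critical long-range percolation II: Low effective dimension. Preprint, 2025.
20. G. Kozma. Percolation on a product of two trees. *Ann. Probab.* 39 (2011). arXiv:1003.5240.
21. G. Kozma. The triangle and the open triangle. *Ann. Inst. Henri Poincaré Probab. Stat.* 47 (2011).
22. R. Lyons. Random walks and the growth of groups. *C. R. Acad. Sci. Paris Sér. I Math.* 320 (1995).
23. OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, 2026. github.com/openai/math.
24. Y. Peres, G. Pete and A. Scolnicov. Critical percolation on certain nonunimodular graphs. *New York J. Math.* 12 (2006).
25. R. H. Schonmann. Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs. *Comm. Math. Phys.* 219 (2001).
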